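\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.05in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title[The fourth moment in the Piltz divisor problem]{The fourth moment of the error term in the Piltz divisor problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11N37, 11L07, 11M06}
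\keywords{Divisor function, Piltz divisor problem, moments, large values, exponential sums, Riemann zeta-function}

\begin{document}

\begin{abstract}
Let $\Delta_k(x)$ be the error term in the asymptotic formula for the summatory function of the $k$-fold divisor function. We prove, unconditionally, asymptotic formulas with power-saving error terms for the third and fourth moments of $\Delta_3(x)$. Asymptotic formulas were previously known only for moments of order less than $3$. The proof has two main ingredients. One is a large value estimate for exponential sums with a general curved phase, which passes the Hal\'asz--Montgomery threshold $N^{3/4}$. Estimates of this kind were found by Guth and Maynard for the phase $\log n$ and by de Faveri and Pandey for the phase $n^{1/2}$; ours covers $n^{\alpha}$ for every $\alpha\neq 0,\frac12,1$. The other is an argument about sets whose differences lie close to logarithms of fractions. Using the twelfth moment bound of de Faveri and Pandey, we also show that Tong's asymptotic formula for the mean square of $\Delta_4(x)$ holds unconditionally.
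\end{abstract}

\maketitle

\section{Introduction and results}

Let $d_k(n)$ denote the $k$-fold divisor function, and put
\[
\Delta_k(x):=\sum_{n\leq x}d_k(n)-\operatorname*{Res}_{s=1}\frac{\zeta^k(s)x^s}{s}.
\]
It is conjectured \cite[\S 12.4]{titchmarsh} that $\Delta_k(x)\ll x^{\frac12-\frac1{2k}+\eps}$. This is open for every $k\geq2$, and the main evidence for it comes from moments. For $k=2$, the work of Cram\'er, Tsang~\cite{tsang}, Heath-Brown~\cite{hb92} and Zhai~\cite{zhai} gives asymptotic formulas for the moments up to the ninth. We ask which moments can be evaluated when $k\geq3$.

Tong~\cite{tong} evaluated the mean square of $\Delta_3$ in 1956. In 1992, Heath-Brown~\cite{hb92} showed that $x^{-1/3}\Delta_3(x)$ has a limiting distribution with a density, that its absolute moments of order less than $3$ converge, and that $\int_1^X|\Delta_3(x)|^3\,dx\ll X^{2+\eps}$. This range has not been extended since; see the survey \cite[\S3.1]{zhaisurvey}. For the fourth moment the expected order is $X^{7/3}=X^{224/96}$, while the best known bound is
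\[
\int_1^X\Delta_3^4(x)\,dx\ll X^{235/96+\eps},
\]
due to Ivi\'c~\cite[Theorem~13.10]{ivic}. Baluyot and Castillo~\cite{bc} use the fourth moment of $\Delta_k$ in their study of sign changes. They bound it by $X^{3-\frac1{k-1}+\eps}$ on the Lindel\"of hypothesis, and they point out that the conjecture above would give $X^{3-\frac2k+\eps}$.

We evaluate the third and fourth moments of $\Delta_3$ without any hypothesis. For positive integers $a$ and $b$, define
\[
s_{a,b}:=\sum_{n_1^{1/3}+\cdots+n_a^{1/3}=n_{a+1}^{1/3}+\cdots+n_{a+b}^{1/3}}\ \prod_{i=1}^{a+b}\frac{d_3(n_i)}{n_i^{2/3}},
\]
where the $n_i$ run through the positive integers.

\begin{thm}\label{thm:main}
The series $s_{2,1}$, $s_{2,2}$ and $s_{3,1}$ converge, and there is an absolute constant $\delta>0$ such that
\begin{align*}
\int_1^X\Delta_3^3(x)\,dx&=\frac{s_{2,1}}{8\sqrt3\,\pi^3}X^2+O(X^{2-\delta}),\\
\int_1^X\Delta_3^4(x)\,dx&=\frac{3s_{2,2}+4s_{3,1}}{168\,\pi^4}X^{7/3}+O(X^{7/3-\delta}).
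\end{align*}
\end{thm}

The proof goes a little beyond the fourth moment.

\begin{thm}\label{thm:real}
There is a constant $A_0>4$ such that, for every real $A$ with $0<A<A_0$, the quantity $X^{-1-A/3}\int_1^X|\Delta_3(x)|^A\,dx$ tends to a finite positive limit as $X\to\infty$.
\end{thm}

We do not compute $\delta$ or $A_0$. The fourth is the last integer moment that can be treated without improving Kolesnik's bound~\cite{kolesnik}
\begin{equation}\label{kolesnik}
\Delta_3(x)\ll x^{43/96+\eps}.
\end{equation}
Indeed, a large value $V$ of $|\Delta_3|$ persists, up to a factor $2$, on an interval of length $\gg Vx^{-\eps}$. The conjectured bound for the fifth absolute moment would therefore imply $\Delta_3(x)\ll x^{4/9+\eps}$, and $4/9<43/96$.

By Vorono\"i's formula, both theorems reduce to counting the large values of sums of the shape $\sum_{n\asymp N}d_3(n)e(3(nx)^{1/3})$. This leads us to the general exponential sum
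\begin{equation}\label{Ddef}
D(t)=\sum_{aN\leq n\leq bN}c_n\,e\big(tf(n/N)\big),\qquad |c_n|\leq1,
\end{equation}
where $0<a<b$ are fixed and $f$ is a fixed real function that is smooth near $[a,b]$. If $f'f''\neq0$ and $\cW$ is a $1$-separated subset of an interval of length $T\geq N$, then the mean value theorem gives $\sum_{t\in\cW}|D(t)|^2\ll TN$. The method of Hal\'asz, Montgomery~\cite{montgomery} and Huxley~\cite{huxley} does better when $|D(t)|$ is much larger than $N^{3/4}$ on $\cW$, but it gains nothing at $N^{3/4}$.

Guth and Maynard~\cite{gm} were the first to pass this threshold, for $f(u)=\log u$. Their proof uses the multiplicative structure of Dirichlet polynomials. De Faveri and Pandey~\cite{dfp} recently passed it for $f(u)=u^{1/2}$ and for small perturbations of this function. Their proof uses the fact that Poisson summation turns a square root into a quadratic phase. See \cite{guth} for a survey of such problems. We need the case $f(u)=u^{1/3}$, which has neither feature.

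\begin{thm}\label{thm:large}
Suppose that none of the functions
\begin{equation}\label{curvature}
f',\qquad f'',\qquad \Big(\frac{(f')^2f'''}{(f'')^2}-3f'\Big)'
\end{equation}
vanishes on $[a,b]$. Let $0<\eta\leq1/2$ and $\delta=\eta/3000$. Let $N\geq2$ and $T\geq N^{1+\eta}$, and let $D$ be given by \eqref{Ddef}. If $\cW$ is a $1$-separated subset of an interval of length $T$, and $|D(t)|\geq N^{3/4-\delta}$ for all $t\in\cW$, then
\[
\sum_{t\in\cW}|D(t)|^2\ll TN^{1-\delta},
\]
with implied constant depending only on $f$, $a$, $b$ and $\eta$.
\end{thm}

If $f'(u)$ is a multiple of $u^{\alpha-1}$, then the last function in \eqref{curvature} equals $\frac{1-2\alpha}{\alpha-1}f''$. Thus Theorem~\ref{thm:large} applies to $u^{\alpha}$ for all real $\alpha\neq0,\frac12,1$, and the only nonlinear monomial it omits is the one treated in \cite{dfp}. It also applies to $\log u$, where it gives a short proof of the theorem of Guth and Maynard with a much smaller saving.

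Theorem~\ref{thm:large} handles one of two critical configurations in the proof of Theorem~\ref{thm:main}. In the other, the ratios of the points at which $\Delta_3$ is large are very often close to fractions of one particular size. We exclude this in Section~\ref{sec:boundary} by counting triangles in the associated graph.

Our last result concerns $k=4$. Tong~\cite{tong} evaluated the mean square of $\Delta_k$ on the assumption that $\int_1^T|\zeta(\sigma+it)|^{2k}\,dt\ll T^{1+\eps}$ for some $\sigma<\frac12+\frac1{2k}$. For $k=4$ this requires $\sigma<5/8$, and Heath-Brown~\cite{hb81} obtained exactly $\sigma=5/8$.

\begin{thm}\label{thm:four}
There is a $\sigma<5/8$ such that $\int_1^T|\zeta(\sigma+it)|^8\,dt\ll T^{1+\eps}$. Consequently, for some $\delta>0$,
\[
\int_1^X\Delta_4^2(x)\,dx=\frac{1}{14\pi^2}\sum_{n=1}^{\infty}\frac{d_4^2(n)}{n^{5/4}}\,X^{7/4}+O(X^{7/4-\delta}).
\]
\end{thm}

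This is a short deduction from the twelfth moment bound in \cite{dfp} and the Guth--Maynard case of Theorem~\ref{thm:large}. The proofs of Theorems~\ref{thm:main}, \ref{thm:real} and \ref{thm:large} use no result from \cite{dfp} or \cite{gm}.

Section~\ref{sec:notation} fixes the notation, and Section~\ref{sec:lemmas} collects standard tools. Theorem~\ref{thm:large} is proved in Section~\ref{sec:large}. Section~\ref{sec:fractions} contains a spacing lemma, which we combine with Theorem~\ref{thm:large} in Section~\ref{sec:voronoi} to count the large values of the Vorono\"i sums. Theorems~\ref{thm:main} and \ref{thm:real} follow in Section~\ref{sec:moments}, and Theorem~\ref{thm:four} in Section~\ref{sec:four}.

\section{Notations and conventions}\label{sec:notation}

We write $e(x)=e^{2\pi ix}$. The notation $F\prec G$ means that $F\ll_{\eps}T^{\eps}G$ for every $\eps>0$; whenever we use it, all lengths and cardinalities are bounded by a fixed power of $T$. A set is \emph{$h$-separated} if distinct elements differ by at least $h$. A \emph{weight} is a fixed smooth function with compact support in $(0,\infty)$. Implied constants may depend on the weights and on $f$, $a$, $b$. We apply results stated for coefficients bounded by $1$ to divisor-bounded coefficients, after dividing by the maximum of the coefficients.

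For a matrix, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{\mathrm{HS}}$ is the Hilbert--Schmidt norm. We use the Fej\'er kernel
\[
\Theta(t)=\frac1{2\pi}\Big(\frac{\sin(t/2)}{t/2}\Big)^2,\qquad \widehat\Theta(\xi):=\int_{\R}\Theta(t)e^{it\xi}\,dt=\max\{0,1-|\xi|\},
\]
which is $\gg1$ on $[-3,3]$. To pass from sums to integrals, we use the inequality
\begin{equation}\label{sobolev}
\max_I|g|^2\ll \ell^{-1}\int_I|g|^2+\ell\int_I|g'|^2
\end{equation}
for an interval $I$ of length $\ell$.

\section{Lemmata}\label{sec:lemmas}

We begin with a discrete form of H\"ormander's bound for oscillatory integral operators~\cite{hormander}.

\begin{lem}\label{lem:sieve}
Let $d\in\{1,2\}$ and $\Lambda\geq1$. Let $\Omega,\Omega'\subset\R^d$ be boxes of bounded diameter. Suppose that, on a neighborhood of fixed size of $\Omega\times\Omega'$, the real function $\Psi(x,y)$ has bounded derivatives of each positive order and satisfies $|\det(\partial^2\Psi/\partial x_i\partial y_j)|\gg1$. Let $A\subset\Omega$ and $B\subset\Omega'$ have at most $K_A$ and $K_B$ points, respectively, in any cube of side $1/\Lambda$. If $|\alpha_x|\leq1$, then
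\[
\sum_{y\in B}\Big|\sum_{x\in A}\alpha_xe(\Lambda\Psi(x,y))\Big|^2\ll\Lambda^dK_AK_B|A|.
\]
\end{lem}
\begin{proof}
After dividing the boxes into $O(1)$ smaller ones, we may assume that the $y$-gradient of $\Psi(x,y)-\Psi(x',y)$ has size $\gg|x-x'|$ on the support of a smooth cutoff $\chi\geq0$ that equals $1$ near $\Omega'$. All $y$-derivatives of this difference are $\ll|x-x'|$. Let $g(y)$ be the inner sum. Applying \eqref{sobolev} in each variable with $\ell\asymp1/\Lambda$ gives
\[
\sum_{y\in B}|g(y)|^2\ll K_B\Lambda^d\sum_{|\iota|\leq d}\int\big|\Lambda^{-|\iota|}\partial^{\iota}g(y)\big|^2\chi(y)\,dy.
\]
On opening the square and integrating by parts, we see that each integral is
\[
\ll\sum_{x,x'\in A}(1+\Lambda|x-x'|)^{-3}\ll K_A|A|.\qedhere
\]
\end{proof}

Next, let $f$ be smooth with $f'>0$ and $f''\neq0$ on an open interval that contains the support of a weight $w$. For $y$ in the range of $1/f'$, define $u=u(y)$ by $yf'(u)=1$, and put
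\begin{equation}\label{psidef}
\psi(y)=yf(u)-u,\qquad w^*(y)=e\big(\tfrac18\operatorname{sgn}f''\big)\,w(u)\,|f''(u)|^{-1/2}.
\end{equation}
Extended by zero, $w^*$ is a weight.

\begin{lem}\label{lem:poisson}
Let $N\geq1$ and $G(t)=\sum_nw(n/N)e(tf(n/N))$. For $t\geq1$,
\[
G(t)=\frac{N}{t^{1/2}}\sum_{m\geq1}w^*\Big(\frac t{mN}\Big)e\Big(mN\psi\Big(\frac t{mN}\Big)\Big)+O\big(Nt^{-2}+t^{-1/2}\big).
\]
In particular, $G(t)\ll N(1+|t|)^{-2}+|t|^{1/2}$ for all real $t$.
\end{lem}
\begin{proof}
Poisson summation gives $G(t)=N\sum_m\int w(u)e(tf(u)-mNu)\,du$. By integration by parts, the terms other than those with $m\geq1$ and $mN\asymp t$ contribute $O(Nt^{-2})$. There are $O(t/N)$ remaining integrals, and the method of stationary phase evaluates each of them with an error $O(t^{-3/2})$.
\end{proof}

The two classical large value estimates mentioned in the introduction follow from these lemmas.

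\begin{lem}\label{lem:classical}
Let $D$ be given by \eqref{Ddef}, with $f'f''\neq0$ on $[a,b]$. Let $\cW$ be a $1$-separated subset of an interval of length $T\geq1$, and suppose that $|D|\geq V>0$ on $\cW$. Then
\[
\sum_{t\in\cW}|D(t)|^2\ll N^2+T\min\{N,\ N^4V^{-4}\}.
\]
\end{lem}
\begin{proof}
We may assume that $f'>0$ and $\cW\subset[0,T]$. The bound $N^2+TN$ is Lemma~\ref{lem:sieve} with $\Psi=xy$, $x=f(n/N)$, $y=t/T$ and $\Lambda=T$. For the other bound we may assume that $V\geq N^{3/4}$. Take $w\geq0$ with $w\geq1$ on $[a,b]$. Duality and Lemma~\ref{lem:poisson} give
\[
\sum_{t\in\cW}|D(t)|^2\ll N\max_{t\in\cW}\sum_{t'\in\cW}|G(t-t')|\ll N^2+NT^{1/2}|\cW|.
\]
If $T$ is at most a small multiple of $V^4/N^2$, then the last term is absorbed by the left-hand side. In general we divide $[0,T]$ into intervals of that length.
\end{proof}

For sums with smooth coefficients we have sharp fourth moments.

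\begin{lem}\label{lem:smooth}
Let $w$ be a weight, let $1\leq N\leq T^2$, and let $\cI=[c_1T,c_2T]$ with fixed $0<c_1<c_2$.
\begin{enumerate}
\item[(i)] If $\cW\subset\cI$ is $1$-separated and $G(t)=\sum_nw(n/N)e(t(n/N)^{1/3})$, then $\sum_{t\in\cW}|G(t)|^4\prec TN^2$.
\item[(ii)] If $Z(t)=\sum_nw(n/N)n^{it}$, then $\int_{\cI}|Z(t)|^4\,dt\prec TN^2$, and $Z(t)\prec N^{1/2}T^{1/6}$ on $\cI$.
\end{enumerate}
\end{lem}
\begin{proof}
Robert and Sargos~\cite[Theorem~2]{rs} proved that, for fixed real $\alpha\neq0,1$, the number of quadruples of integers in $(M,2M]$ with $|m_1^{\alpha}+m_2^{\alpha}-m_3^{\alpha}-m_4^{\alpha}|\leq M^{\alpha}/T$ is $\ll M^{2+\eps}+M^{4+\eps}/T$. Hence
\begin{equation}\label{RS}
\int_{|t|\ll T}\Big|\sum_{m\asymp M}c_me\big(t(m/M)^{\alpha}\big)\Big|^4dt\prec TM^2\qquad(M\leq T^{1/2},\ |c_m|\leq1).
\end{equation}
Since $G'$ has the same form as $G$, for (i) it suffices by \eqref{sobolev} to bound $\int_{\cI}|G|^4$. If $N\leq T^{1/2}$, we use \eqref{RS} directly. Otherwise we apply Lemma~\ref{lem:poisson}, in which $\psi(y)=2(y/3)^{3/2}$. The dual sum is over $m\asymp M=T/N$, and its phase is $t_1(m/M)^{-1/2}$ with $t_1=2(t/3)^{3/2}T^{-1/2}$. We separate the variables in $w^*$ by Mellin inversion and change the variable from $t$ to $t_1$. Then \eqref{RS} gives $\int_{\cI}|G|^4\prec N^4T^{-2}\cdot TM^2+T\ll TN^2$.

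For (ii), Mellin inversion gives
\[
Z(t)\ll1+N^{1/2}\int_{\R}|\zeta(\tfrac12+it+iu)|(1+|u|)^{-10}\,du\qquad(t\in\cI).
\]
We conclude with the fourth moment of $\zeta$ and the Weyl bound \cite[Chapters~5 and~7]{titchmarsh}.
\end{proof}

Finally, we need a smoothed Vorono\"i formula. Fix a smooth function $\varpi\geq0$ that is supported in $[0,1]$ and has integral $1$.

\begin{lem}\label{lem:voronoi}
If $X\leq x\leq2X$ and $X^{1/4}\leq H\leq X^{1/3}$, then
\[
\Delta_3(x)=\frac1{\pi\sqrt3}\sum_{n=1}^{\infty}\frac{d_3(n)}{n^{2/3}}\int\varpi(s)(x+Hs)^{1/3}\cos\big(6\pi(n(x+Hs))^{1/3}\big)\,ds+O(HX^{\eps}).
\]
For every $j$, the $n$th integral is $\ll_jX^{1/3}(1+Hn^{1/3}X^{-2/3})^{-j}$.
\end{lem}
\begin{proof}
The last assertion follows by integration by parts. Ivi\'c~\cite{ivic97} proved that, for smooth $g$ with compact support in $(0,\infty)$,
\[
\sum_nd_3(n)g(n)=\operatorname*{Res}_{s=1}\Big(\zeta^3(s)\int g(y)y^{s-1}\,dy\Big)+\sum_nd_3(n)\int g(y)U(ny)\,dy.
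\]
Here $U(y)$ has, for $y\gg1$, a complete asymptotic expansion in the functions $y^{-j/3}e(\pm3y^{1/3})$, $j\geq1$, with leading term $-\frac2{\sqrt3}y^{-1/3}\sin(6\pi y^{1/3})$. Thus $U$ has a primitive $U_1$ with an expansion of the same kind, whose leading term is $\frac1{\pi\sqrt3}y^{1/3}\cos(6\pi y^{1/3})$ and whose other terms are bounded.

Take $g(y)=g_0(y)\int\varpi(s)\mathbf 1_{y\leq x+Hs}\,ds$, where $g_0$ is a fixed smooth function equal to $0$ for $y\leq1/4$ and to $1$ for $y\geq1/2$. The $n$th integral equals $-n^{-1}\int g'(y)U_1(ny)\,dy$. By further integration by parts, the range $y\leq1/2$ contributes $O(1)$ to the whole series. Therefore
\[
\int\varpi(s)\Delta_3(x+Hs)\,ds=\sum_n\frac{d_3(n)}n\int\varpi(s)U_1(n(x+Hs))\,ds+O(1).
\]
The lower order terms of $U_1$ contribute $O(X^{\eps})$, as we see by estimating trivially for $n\leq X^2$ and integrating by parts for $n>X^2$. The left-hand side is $\Delta_3(x)+O(HX^{\eps})$.
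\end{proof}

\section{Large values of exponential sums with a curved phase}\label{sec:large}

At the threshold $N^{3/4}$, the Hal\'asz--Montgomery method produces bilinear sums with a phase of size $Q$, taken over two sets of about $Q^{1/2}$ points each. For such sums the large sieve only recovers the trivial bound. We show that there is cancellation if the sets are not concentrated at one coarse scale and $(\log|\psi''|)''\neq0$. The second condition says that the function $\psi(x-y)$ has a mixed derivative that is not locally a product of a function of $x$ and a function of $y$. Some such condition is needed, since there may be no cancellation when $\psi$ is quadratic and the sets are arithmetic progressions. The lemma is similar in spirit to the fractal uncertainty principle of Dyatlov and Zahl~\cite{dz}.

\begin{lem}\label{lem:bilinear}
Let $\psi$ be a fixed real function that is smooth near a compact interval $\mathcal J$, with $\psi''\neq0$ and $(\log|\psi''|)''\neq0$ on $\mathcal J$. Let $I_0$ and $J_0$ be intervals with $I_0-J_0\subset\mathcal J$. Let $Q\geq1$, $P\geq Q^{1/2}$ and $Q^{-1/3}\leq\rho\leq1$. Suppose that $A\subset I_0$ and $B\subset J_0$ are $1/Q$-separated, and that each has at most $\rho^2P$ points in any interval of length $\rho^2$. If $|\alpha_x|,|\beta_y|\leq1$, then
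\[
\cB:=\sum_{x\in A}\sum_{y\in B}\alpha_x\beta_y\,e(Q\psi(x-y))\ll\rho^{1/28}P^2.
\]
\end{lem}
\begin{proof}
We have $|A|,|B|\ll P$, so we may assume that $\rho$ is small. Put $\theta=\rho^{1/7}$ and $\ell=1/(Q\rho^2)$, so that $\ell\leq\rho$.

We first remove clusters. Divide $J_0$ into intervals $J=[y_J,y_J+\ell)$, and write $y=y_J+\ell v$ for $y\in J$. Then
\[
Q\psi(x-y)=Q\psi(x-y_J)+\rho^{-2}\Psi(v,x),\qquad\Psi(v,x)=-v\int_0^1\psi'(x-y_J-s\ell v)\,ds,
\]
and $\Psi_{vx}=-\psi''(x-y)$. The points $v$ are $\rho^2$-separated. Lemma~\ref{lem:sieve} with $d=1$ and $\Lambda=\rho^{-2}$ gives
\[
\sum_{x\in A}\Big|\sum_{y\in B\cap J}\beta_ye(Q\psi(x-y))\Big|^2\ll\rho^{-2}\cdot\rho^2P\cdot|B\cap J|.
\]
So $J$ contributes $O(P|B\cap J|^{1/2})$ to $\cB$. The intervals with $|B\cap J|>1/\theta$ contribute $O(\theta^{1/2}P^2)$ in total, and we delete their points from $B$. We then treat $A$ in the same way. We may thus assume that
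\begin{equation}\label{nocluster}
\text{$A$ and $B$ have $O(1/\theta)$ points in any interval of length $\ell$.}
\end{equation}

Now divide $I_0$ and $J_0$ into intervals of length $\rho$. Each contains $O(\rho P)$ points. Let $\mathcal P_A$ be the set of pairs $(x,x')\in A^2$ that lie in a common interval, and define $\mathcal P_B$ similarly. Then $|\mathcal P_A|,|\mathcal P_B|\ll\rho P^2$. We apply H\"older's inequality to the $O(\rho^{-2})$ pairs of intervals, and the Cauchy--Schwarz inequality twice within each pair. This gives
\begin{equation}\label{holder}
|\cB|^4\ll\rho^{-6}(\rho P)^4\,\Sigma,\qquad\Sigma=\sum_{(x,x')\in\mathcal P_A}\ \sum_{(y,y')\in\mathcal P_B}e(Q\,\square\psi),
\end{equation}
where, for any smooth function $g$,
\begin{align*}
\square g&:=g(x-y)-g(x'-y)-g(x-y')+g(x'-y')\\
&\phantom{:}=-(x'-x)(y'-y)\int_0^1\!\!\int_0^1g''\big(x-y+s(x'-x)-s'(y'-y)\big)\,ds\,ds'.
\end{align*}

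Since $\theta\rho\geq\rho^2$, there are $O(\theta\rho P^2)$ pairs with $|x-x'|<\theta\rho$, and the same holds for $B$. The terms that involve such a pair contribute $O(\theta\rho^2P^4)$ to $\Sigma$. We divide the other terms dyadically, writing
\[
x'=x+\rho_1u,\qquad y'=y+\rho_2v,\qquad1\leq|u|,|v|<2,\qquad\theta\rho\leq\rho_1,\rho_2\leq\rho,
\]
and we fix the signs of $u$ and $v$. By the integral formula, $\square\psi=\rho_1\rho_2\Psi(x,u;y,v)$, where $\Psi$ has bounded derivatives.

The mixed Hessian determinant of $\square\psi$ with respect to $(x,x')$ and $(y,y')$ is
\[
\psi''(x-y)\psi''(x'-y')-\psi''(x-y')\psi''(x'-y).
\]
The ratio of the two products is $\exp(\square\log|\psi''|)$. Since $(\log|\psi''|)''\neq0$, the determinant has absolute value $\asymp\rho_1\rho_2$. Passing to the variables $(x,u)$ and $(y,v)$ multiplies it by $\rho_1\rho_2$, and dividing the phase by $\rho_1\rho_2$ multiplies it by $(\rho_1\rho_2)^{-2}$. Hence the mixed Hessian determinant of $\Psi$ has absolute value $\asymp1$.

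We apply Lemma~\ref{lem:sieve} with $d=2$ and $\Lambda=Q\rho_1\rho_2\geq\theta^2/\ell\geq1$. If $(x,u)$ lies in a given square of side $1/\Lambda$, then $x$ and $x'$ are each confined to an interval of length $O(\ell\theta^{-2})$. By \eqref{nocluster}, the square contains $O(\theta^{-6})$ of our points, and the same holds for $(y,v)$. So the dyadic part of $\Sigma$ is $\ll Q\rho_1\rho_2\cdot\theta^{-6}\rho P^2$. Summing over $\rho_1$ and $\rho_2$ and using $Q\leq P^2$, we obtain
\[
\Sigma\ll\theta\rho^2P^4+\theta^{-6}\rho^3P^4\ll\theta\rho^2P^4.
\]
Now \eqref{holder} gives $\cB\ll\theta^{1/4}P^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
By conjugation, subdivision and translation, we may assume that $f'>0$, $T=N^{1+\eta}$ and $\cW\subset[0,T]$. We may also assume that $N$ is large. By Lemma~\ref{lem:classical}, the points with $|D(t)|\geq N^{3/4+\delta}$ contribute $O(N^2+TN^{1-4\delta})$. It therefore suffices to prove that
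\begin{equation}\label{goal}
|\cW|\ll TN^{-1/2-3\delta}.
\end{equation}
Put $V=N^{3/4-\delta}$, $L=N^{1-\eta}$ and $\xi_n=f(n/N)$.

We first show that most of $\cW$ is not concentrated at the scale $L$, by a mean square argument of the kind used by C\'ordoba~\cite{cordoba}. Let $\nu(y)$ be the number of $t\in\cW$ with $|t-y|\leq L$. By \eqref{sobolev},
\[
V^2\nu(y)\ll\int\big(|D(t)|^2+|D'(t)|^2\big)\Theta\Big(\frac{t-y}L\Big)dt=L\sum_{|\xi_n-\xi_{n'}|\leq1/L}c_{n,n'}\,e\big(y(\xi_n-\xi_{n'})\big),
\]
where $c_{n,n'}\ll1$. We square this and integrate against $\Theta(y/T)$. The result is $V^4\int\nu^2\ll TL^2\mathcal N$, where $\mathcal N$ counts the solutions of
\[
|(\xi_{n+h}-\xi_n)-(\xi_{m+h'}-\xi_m)|\leq1/T,\qquad h,h'\ll N^{\eta}.
\]
There are $O(N^2)$ solutions with $h=h'=0$. For the others we may assume by symmetry that $h'\neq0$. As a function of $m$, the difference $\xi_{m+h'}-\xi_m$ is monotone, with derivative of size $\asymp|h'|/N^2$. So each choice of $n,h,h'$ leaves $O(1+N^2/(T|h'|))$ choices of $m$, and
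\[
\mathcal N\ll N^2+N^{1+2\eta}+N^{3+\eta}T^{-1}\log N\ll N^2\log N.
\]
If we divide $[0,T]$ into intervals $I$ of length $L$, it follows that
\[
\sum_I|\cW\cap I|^2\leq\frac1L\int\nu^2\ll TLN^{-1+4\delta}\log N.
\]
The intervals with $|\cW\cap I|>LN^{-1/2+8\delta}$ contain $O(TN^{-1/2-4\delta}\log N)$ points in all, which is acceptable in \eqref{goal}. After deleting these points, we have
\begin{equation}\label{spread}
|\cW\cap I|\ll|I|\,N^{-1/2+8\delta}\qquad\text{for every interval $I$ of length $|I|\geq L$.}
\end{equation}

Now put $M=N^{5\delta}$, and let $\cW_0$ be the part of $\cW$ in an interval of length $MN$. Write $R=|\cW_0|$. Choose a weight $w\geq0$ with $w\geq1$ on $[a,b]$, supported in an open interval on which the functions \eqref{curvature} do not vanish. For suitable $\alpha_t$ of modulus $1$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:poisson} give
\begin{equation}\label{halasz}
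R^2V^2\ll N\sum_{t,t'\in\cW_0}\alpha_t\overline{\alpha_{t'}}\,G(t-t')\ll N^2R+NR^2+N^{3/2}\sum_{1\leq m\ll M}|\cB_m|.
\end{equation}
Here, with $Q=mN$ and $w^{\dagger}(y)=y^{-1/2}w^*(y)$,
\[
\cB_m=\sum_{t,t'\in\cW_0}\alpha_t\overline{\alpha_{t'}}\,w^{\dagger}\Big(\frac{t-t'}Q\Big)e\Big(Q\psi\Big(\frac{t-t'}Q\Big)\Big).
\]

From \eqref{psidef} we find that $u'(y)=-(f')^2/f''$ and $\psi'(y)=f(u)$. Hence
\[
\psi''(y)=-\frac{(f')^3}{f''}(u),\qquad(\log|\psi''|)'(y)=\Big(\frac{(f')^2f'''}{(f'')^2}-3f'\Big)(u).
\]
By \eqref{curvature}, $\psi$ satisfies the hypotheses of Lemma~\ref{lem:bilinear} on an interval $\mathcal J$ whose interior contains the support of $w^{\dagger}$.

Divide the ranges of $x=t/Q$ and $y=t'/Q$ into intervals of small fixed length. Only $O(M)$ pairs $(I_0,J_0)$ contribute to $\cB_m$, and they satisfy $I_0-J_0\subset\mathcal J$. For each pair we separate the variables in $w^{\dagger}(x-y)$ by Fourier inversion. By \eqref{spread}, Lemma~\ref{lem:bilinear} applies with $\rho=N^{-\eta/2}$ and $P\asymp N^{1/2+13\delta}$. Therefore
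\[
\sum_{m\ll M}|\cB_m|\ll M^2N^{1+26\delta-\eta/56}=N^{1+36\delta-\eta/56}\leq N.
\]
Inserting this into \eqref{halasz}, we obtain $R\ll N^{1/2+2\delta}$. Since $\cW$ is covered by $O(T/(MN))$ sets $\cW_0$, this proves \eqref{goal}.
\end{proof}

\section{Differences close to logarithms of fractions}\label{sec:fractions}

The \emph{height} of a positive rational number is the larger of its numerator and denominator in lowest terms. We use the following elementary count.

\begin{lem}\label{lem:sector}
Let $L,T\geq1$ and $\xi\in\R$. Consider the pairs of positive integers $m,n\leq L$ with $|\log(m/n)-\xi|\leq3/T$. Either they all have the same ratio $m/n$, or there are $O(L^2/T)$ of them.
\end{lem}
\begin{proof}
These points and the origin lie in a convex set of area $O(L^2/T)$. If they are not collinear, then Pick's theorem shows that their number is at most six times the area of their convex hull.
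\end{proof}

Let $T\geq2$, let $\cC$ be a $1/T$-separated set of $R\geq1$ real numbers, and let $P(t)=\sum_{n\leq L}p_nn^{it}$ with $|p_n|\leq1$. We define a positive semidefinite matrix $\bK=\bK(P,\cC)$, indexed by $z,z'\in\cC$, by
\begin{equation}\label{Kdef}
\begin{split}
\bK_{z,z'}&=\frac1{LT}\int|P(t)|^2e^{it(z-z')}\Theta\Big(\frac tT\Big)dt\\
&=\frac1L\sum_{m,n\leq L}p_m\overline{p_n}\,\widehat\Theta\Big(T\Big(z-z'+\log\frac mn\Big)\Big).
\end{split}
\end{equation}
Given $B\geq1$, we write $\bK=\bK'+\bK''$, where $\bK'$ consists of the terms in which $m/n$ has height at most $B$. The next lemma is a dual form of Heath-Brown's estimate for double zeta sums~\cite{hb79}, and we use his device of squaring the polynomial.

\begin{lem}\label{lem:K}
With this notation,
\begin{enumerate}
\item[(i)] every entry of $\bK''$ is $O(1/B+L/T)$;
\item[(ii)] $\|\bK'\|\prec1+(R/B)^{1/2}+(RB^2/T)^{1/2}$;
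\item[(iii)] $\|\bK\|\prec1+R^{3/4}T^{-1/4}+RL/T$.
\end{enumerate}
\end{lem}
\begin{proof}
A fraction of height $h$ arises from at most $L/h$ pairs $(m,n)$, so (i) follows from Lemma~\ref{lem:sector}.

Let $\phi(L)$ be the supremum of $\|\bK(P,\cC)\|$ over all $P$ of length $L$, and let $\Phi=\sup_{1\leq B'\leq B}\phi(B')$. The part of $\bK'$ that comes from heights in $(B'/2,B']$ is dominated, entry by entry, by twice the nonnegative matrix attached to $\sum_{n\leq B'}n^{it}$. Summing over $B'=B,B/2,\dots$ gives $\|\bK'\|\prec\Phi$. Together with (i), this shows that
\begin{equation}\label{reflect}
\phi(L)\prec\Phi+R/B+RL/T.
\end{equation}
For a unit vector $(c_z)$, the measure $T^{-1}|\sum_zc_ze^{itz}|^2\Theta(t/T)\,dt$ has total mass $1$, because $\cC$ is $1/T$-separated. The Cauchy--Schwarz inequality and the divisor bound therefore give $\phi(B')^2\prec\phi(B'^2)$. Applying \eqref{reflect} with $L=B'^2$, we find that
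\[
\Phi^2\prec\Phi+R/B+RB^2/T.
\]
Thus $\Phi$ satisfies the bound in (ii), and (ii) follows. For (iii), take $B=(RT)^{1/4}$ in \eqref{reflect}.
\end{proof}

\section{Large values of the Vorono\"i sums}\label{sec:voronoi}

Fix a weight $w$ supported in $[1/2,2]$. For $N_1,N_2,N_3\geq1$, put $N=N_1N_2N_3$ and $\lambda=N^{1/3}$, and define
\begin{equation}\label{Sdef}
S(y)=\sum_{n_1,n_2,n_3}w\Big(\frac{n_1}{N_1}\Big)w\Big(\frac{n_2}{N_2}\Big)w\Big(\frac{n_3}{N_3}\Big)\,e\Big(y\Big(\frac{n_1n_2n_3}N\Big)^{1/3}\Big).
\end{equation}
The function $x^{-1/3}\Delta_3(x)$ is built from the sums $\lambda^{-2}S(y)$, and the following proposition is the main step toward Theorem~\ref{thm:main}.

\begin{prop}\label{prop:main}
For every $C\geq2$ there is a $\delta_0>0$ such that the following holds for all large $\lambda$. Suppose that
\[
\lambda^{2-\delta_0}\leq T\leq\lambda^C,\qquad\lambda^{-\delta_0}\leq V\leq(T/\lambda)^{3/8}.
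\]
If $\cY\subset[T,2T]$ is $1$-separated and $|S(y)|\geq V\lambda^2$ for all $y\in\cY$, then $|\cY|\leq TV^{-4}\lambda^{-\delta_0}$.
\end{prop}

The proof occupies the rest of this section.

\subsection{Reduction to exponents}

Suppose that the proposition is false. Then there is a sequence of counterexamples with $\lambda\to\infty$ and $\delta_0\to0$, and $o(1)$ will refer to this sequence. We may assume that $N_1\geq N_2\geq N_3$. After passing to a subsequence,
\[
T=\lambda^{\tau+o(1)},\qquad V=\lambda^{v+o(1)},\qquad N_i=\lambda^{\nu_i+o(1)},
\]
where $\nu_1\geq1\geq\nu_3$, $\nu_1+\nu_2+\nu_3=3$, and
\begin{equation}\label{ranges}
\tau\geq2,\qquad0\leq v\leq\tfrac38(\tau-1).
\end{equation}
The set $\cY$ is nonempty and has at least $\lambda^{\tau-4v-o(1)}$ elements. By discarding points, we may arrange that
\[
R:=|\cY|=\lambda^{r+o(1)},\qquad r=\max\{0,\tau-4v\}.
\]
The set $\cZ=\{3\log(y/T):y\in\cY\}$ is $1/T$-separated.

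Apply Lemma~\ref{lem:classical} to $S$, viewed as a single sum of length $\lambda^3$. This gives
\[
r+2v\leq\max\big\{2,\ \min\{\tau-1,\tau-4v\}\big\}.
\]
But $r+2v\geq\tau-2v>\min\{\tau-1,\tau-4v\}$ for every $v\geq0$. Therefore
\begin{equation}\label{basic}
r+2v\leq2.
\end{equation}

\subsection{The case \texorpdfstring{$v\geq1/2$}{v >= 1/2}}

As is usual for monomial phases (compare \cite{fi}), we absorb some of the variables into $y$. Write
\[
S(y)=\sum_{L/4\leq m\leq4L}b_m\,D\big(y(m/L)^{1/3}\big),\qquad|b_m|\leq b^*=\lambda^{o(1)},
\]
in one of two ways. If $\nu_1>1$, we take $m=n_2n_3$ and $L=N_2N_3$, and $D$ is the sum over $n_1$. If $\nu_1=\nu_2=\nu_3=1$, we take $m=n_3$ and $L=N_3$, and $D$ is the sum over $n_1$ and $n_2$. In both cases $L=\lambda^{l+o(1)}$ with $l<2$.

Divide $\R$ into intervals $I$ of length $1/100$. Let $\mu(I)$ be the number of pairs $(m,y)$ with $L/4\leq m\leq4L$, $y\in\cY$ and $y(m/L)^{1/3}\in I$. Then $\sum_I\mu(I)\leq4RL$. If two pairs fall in the same interval, then the corresponding $z,z'\in\cZ$ satisfy $|z-z'+\log(m/m')|\leq1/(2T)$. Hence $\sum_I\mu(I)^2\ll RL\|\bK\|$, where $\bK$ is the matrix attached to $\sum_{m\leq4L}m^{it}$ and $\cZ$.

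Since $v\geq1/2$, we have $r\leq\tau-2$, and also $r\leq1$ by \eqref{basic}. So $3r\leq\tau$ and $r+l\leq\tau$, and Lemma~\ref{lem:K}(iii) gives
\[
\sum_I\mu(I)^2\leq RL\lambda^{o(1)}.
\]
Now $RV\lambda^2\leq b^*\sum_I\mu(I)\sup_I|D|$. The intervals with $\sup_I|D|<V\lambda^2/(8b^*L)$ contribute at most $RV\lambda^2/2$. We apply the Cauchy--Schwarz inequality to the others. We then split the points at which the suprema are attained into $O(1)$ sets that are $1$-separated. This yields a $1$-separated set $\cW$ of points $t\asymp T$ such that
\begin{equation}\label{transfer}
\min_{t\in\cW}|D(t)|\geq\lambda^{2+v-l-o(1)},\qquad\sum_{t\in\cW}|D(t)|^2\geq\lambda^{r+2v+4-l-o(1)}.
\end{equation}

Suppose that $\nu_1>1$. Lemma~\ref{lem:smooth}(i) and \eqref{transfer} give
\[
(r+2v+4-l)+2(2+v-l)\leq\tau+2(3-l).
\]
That is, $r+4v\leq\tau+l-2<\tau$, contrary to the definition of $r$.

Suppose next that $\nu_1=1$, so that $l=1$ and $D$ has length $N'=N_1N_2=\lambda^{2+o(1)}$. Lemma~\ref{lem:classical} and \eqref{transfer} give
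\[
r+2v\leq\max\{1,\tau-4v+1\}=r+1,
\]
so $v=1/2$ and $r=\tau-2$. Now \eqref{transfer} says that $|D|\geq N'^{\,3/4-o(1)}$ on $\cW$ and that $\sum_{t\in\cW}|D(t)|^2\geq TN'^{\,1-o(1)}$. By \eqref{ranges} we have $\tau\geq7/3$, so $T\geq N'^{\,7/6-o(1)}$. This contradicts Theorem~\ref{thm:large} with $f(u)=u^{1/3}$ and $\eta=1/7$.

\subsection{The case \texorpdfstring{$v<1/2$}{v < 1/2}}

Here $r=\tau-4v$. Put $\gamma=1-2v$, so that $0<\gamma\leq1$, and let $Z_i(t)=\sum_nw(n/N_i)n^{it}$.

Fix a smooth compactly supported function $\chi$ that equals $1$ on $[-10,10]$, and write $\chi(\xi)e(Te^{\xi/3})=\int g(t)e^{it\xi}\,dt$. The second derivative test gives $g(t)\ll T^{-1/2}$. Outside an interval $\cI=[c_1T,c_2T]$, with fixed $0<c_1<1<c_2$, integration by parts gives $g(t)\ll_j(T+|t|)^{-j}$. Taking $\xi=z+\log(n_1n_2n_3/N)$, we see that $S(Te^{z/3})=\cS(z)+O(1)$ for $z\in\cZ$, where
\begin{equation}\label{mellin}
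\cS(z)=\int_{\cI}h(t)Z_1(t)Z_2(t)Z_3(t)e^{itz}\,dt,\qquad h(t)=g(t)N^{-it}\ll T^{-1/2}.
\end{equation}

From now on we use Section~\ref{sec:fractions} with $T'=c_2T$ in place of $T$. We put $L=2N_3$ and $\bK_{\cC}=\bK(Z_3,\cC)$. For $\cC\subset\cZ$, duality, the Cauchy--Schwarz inequality and Lemma~\ref{lem:smooth}(ii) give
\begin{align*}
\sum_{z\in\cC}|\cS(z)|^2&\ll\frac1T\int_{\cI}|Z_1Z_2|^2\,dt\cdot\max_{\|c\|_2=1}\int_{\cI}|Z_3(t)|^2\Big|\sum_{z\in\cC}c_ze^{itz}\Big|^2dt\\
&\prec TN\min\{T^{1/3},\|\bK_{\cC}\|\}.
\end{align*}
Since $r+2v+4-\tau-3=\gamma$, we conclude that $\gamma\leq\tau/3$ and that
\begin{equation}\label{Klower}
\|\bK_{\cC}\|\geq\lambda^{\gamma-o(1)}\qquad\text{whenever }\cC\subset\cZ\text{ and }|\cC|=\lambda^{r+o(1)}.
\end{equation}

If $v=0$, then \eqref{basic} forces $\tau=2$, which contradicts $\gamma\leq\tau/3$. So $v>0$. By \eqref{Klower} and Lemma~\ref{lem:K}(iii),
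\[
1-2v\leq\max\{0,\ r/2-v,\ \nu_3-4v\}.
\]
Only the middle term can be this large, so $r\geq2-2v$. In view of \eqref{basic}, we are left with
\begin{equation}\label{boundary}
r=1+\gamma,\qquad\tau=3-\gamma,\qquad0<\gamma<1.
\end{equation}

\subsection{The remaining configuration}\label{sec:boundary}

Assume \eqref{boundary}. We shall find one set $\cC$ of about $R$ points such that $\cS$ is large on many translates of $\cC$. We then show that this is impossible.

Fix $\kappa$ with $0<\kappa\leq\gamma/3$, and split the matrices at the height $B=\lambda^{1-\kappa}$. For every $1/T'$-separated set $\cC$ with $|\cC|\leq\lambda^{r+o(1)}$, Lemma~\ref{lem:K} gives
\begin{equation}\label{split}
\|\bK_{\cC}'\|\leq\lambda^{\gamma-\kappa+o(1)},\qquad(\bK''_{\cC})_{z,z'}\ll\lambda^{\kappa-1}.
\end{equation}

Join $z,z'\in\cZ$ by an edge if $z'-z$ is within $1/T'$ of the logarithm of a fraction whose height lies in $(\lambda^{1-\gamma/3},L]$. Let $\cC\subset\cZ$ have $\lambda^{r+o(1)}$ elements. By \eqref{Klower} and \eqref{split}, we have $\|\bK''_{\cC}\|_{\mathrm{HS}}\geq\lambda^{\gamma-o(1)}$. So $\bK''_{\cC}$ has at least $\lambda^{2r-2\kappa-o(1)}$ nonzero entries, and each of them corresponds to an edge. Since $\kappa$ may be arbitrarily small, we deduce that $\nu_3=1$ and that
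\begin{equation}\label{dense}
\text{every subset of $\cZ$ with $R\lambda^{-o(1)}$ elements spans $R^2\lambda^{-o(1)}$ edges.}
\end{equation}

Applied to $\cZ$, this shows that $R\lambda^{-o(1)}$ vertices have degree $R\lambda^{-o(1)}$. Among the neighborhoods of these vertices, take the one that spans the fewest edges, and apply \eqref{dense} to it. It follows that the graph has $R^3\lambda^{-o(1)}$ triangles. Hence there are $R^2\lambda^{-o(1)}$ edges $(z,z')$ that each lie in $R\lambda^{-o(1)}$ triangles.

Let $\cF=\{\log(m/n):m,n\leq L\}$. This set has $O(\lambda^2)$ elements. It is $L^{-2}$-separated, and so it is $1/T'$-separated because $\tau>2$. By the pigeonhole principle, at least $\lambda^{2\gamma-o(1)}$ of the edges just found satisfy $|z'-z-d|\leq1/T'$ for one and the same $d\in\cF$, where $e^d$ has height greater than $\lambda^{1-\gamma/3}$. Let $\cH_0$ be the set of their first endpoints $z$. Each $z$ occurs $O(1)$ times, so $|\cH_0|\geq\lambda^{2\gamma-o(1)}$. Define
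\[
\cC=\{q\in\cF:\ |q-q'-d|\leq3/T'\text{ for some }q'\in\cF\}.
\]
Each pair $q,q'$ here gives integers $m,n\leq L^2$ with $q-q'=\log(m/n)$, and each $(m,n)$ arises from at most $\lambda^{o(1)}$ pairs. In the first alternative of Lemma~\ref{lem:sector}, applied with $\xi=d$, the common ratio must be $e^d$. Therefore
\[
|\cC|\leq\lambda^{o(1)}\big(L^2\lambda^{\gamma/3-1}+L^4/T\big)\leq\lambda^{r+o(1)},
\]
and so \eqref{split} holds for this set $\cC$.

If $z''$ forms a triangle with one of the chosen edges $(z,z')$, then $z''-z$ is within $1/T'$ of an element of $\cC$. Also $|\cS(z'')|\gg V\lambda^2$, and $RV^2\lambda^4=\lambda^{6+o(1)}$. Thus, for every $\cH\subset\cH_0$,
\begin{equation}\label{lower}
\sum_{z\in\cH}\sum_{q\in\cC}\ \max_{|s|\leq1/T'}|\cS(z+q+s)|^2\geq|\cH|\,\lambda^{6-o(1)}.
\end{equation}

We now take $\kappa=\frac14\min\{\gamma,1-\gamma\}$ and $|\cH|=\lambda^{4\kappa+o(1)}$, and we bound this sum from above. Fix $s$. By \eqref{mellin}, the matrix $\mathbf M=(\cS(z+q+s))_{q\in\cC,\,z\in\cH}$ factors as $\mathbf A^*\mathbf B$, where $\mathbf A$ and $\mathbf B$ map into $L^2(\cI)$ by
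\[
\mathbf Ac=\overline{Z_3(t)}\sum_{q\in\cC}c_qe^{-itq},\qquad\mathbf Bc=h(t)Z_1(t)Z_2(t)\sum_{z\in\cH}c_ze^{it(z+s)}.
\]
The polynomial $Z_1Z_2$ has length $\lambda^{2+o(1)}$, and we have $12\kappa\leq\tau$ and $4\kappa+2\leq\tau$. Lemma~\ref{lem:K}(iii), applied to $Z_1Z_2$ and $\cH$, therefore gives $\|\mathbf B\|^2\leq N_1N_2\lambda^{o(1)}$. By \eqref{Kdef}, the Hermitian form $\mathbf A^*\mathbf A$ is at most a constant times $TN_3\bK_{\cC}$. Hence
\[
\mathbf M\mathbf M^*\leq\lambda^{o(1)}\,TN\,\bK_{\cC}
\]
as Hermitian forms.

Let $\Pi$ be the orthogonal projection onto the range of $\mathbf M$. Its rank is at most $|\cH|$. Using \eqref{split} and $TN=\lambda^{6-\gamma+o(1)}$, we obtain
\begin{align*}
\|\mathbf M\|_{\mathrm{HS}}^2=\tr(\Pi\mathbf M\mathbf M^*)&\leq\lambda^{6-\gamma+o(1)}\tr(\Pi\bK_{\cC})\\
&\leq\lambda^{6-\gamma+o(1)}\big(|\cH|\,\|\bK'_{\cC}\|+|\cH|^{1/2}\|\bK''_{\cC}\|_{\mathrm{HS}}\big)\\
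&\leq|\cH|\,\lambda^{6-\gamma+o(1)}\big(\lambda^{\gamma-\kappa}+\lambda^{-2\kappa}\lambda^{\gamma+\kappa}\big)\leq|\cH|\,\lambda^{6-\kappa+o(1)}.
\end{align*}
This bound is uniform in $s$. It also holds for $\cS'/T$ in place of $\cS$, since that function again has the form \eqref{mellin}. By \eqref{sobolev}, the left-hand side of \eqref{lower} is at most $|\cH|\lambda^{6-\kappa+o(1)}$. This is a contradiction, and Proposition~\ref{prop:main} is proved.\qed

\section{The third and fourth moments of \texorpdfstring{$\Delta_3(x)$}{Delta3(x)}}\label{sec:moments}

We now prove Theorems~\ref{thm:main} and \ref{thm:real}. As in \cite{tsang} and \cite{zhai}, we separate a short initial part of the Vorono\"i series, whose moments can be computed directly, and we show that the rest is small on average.

Let $\omega\geq0$ be a weight supported in $[1/2,2]$ such that $\sum_{j\geq0}\omega(u/2^j)=1$ for $u\geq1$. For a triple $\mathbf N=(N_1,N_2,N_3)$ of powers of $2$, define $S$ by \eqref{Sdef} with $w(u)=u^{-2/3}\omega(u)$, and put
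\[
F_{\mathbf N}(x)=\lambda^{-2}\operatorname{Re}S\big(3(Nx)^{1/3}\big).
\]
These are the dyadic pieces of the series $\sum d_3(n)n^{-2/3}\cos(6\pi(nx)^{1/3})$. Let $X$ be large, let $X\leq x\leq2X$, and put $Y=X^{1/1000}$. Define
\[
F_0(x)=\sum_{\mathbf N:\,N\leq Y}F_{\mathbf N}(x)=\sum_{n\leq8Y}\frac{b(n)}{n^{2/3}}\cos\big(6\pi(nx)^{1/3}\big),\qquad E(x)=\frac{\pi\sqrt3\,\Delta_3(x)}{x^{1/3}}-F_0(x).
\]
Here $0\leq b(n)\leq d_3(n)$, and $b(n)=d_3(n)$ for $n\leq Y/8$.

We first bound $E$. Let $\delta_0\leq1$ be given by Proposition~\ref{prop:main} with $C=1002$. Put $c=\delta_0/10^4$ and $H=X^{1/3-c}$. In Lemma~\ref{lem:voronoi}, the pieces with $N>X^{1+7c}$ are negligible. Trivial estimates allow us to replace the factor $(x+Hs)^{1/3}$ by $x^{1/3}$ in the other pieces, and $F_0(x+Hs)$ by $F_0(x)$. Thus
\begin{equation}\label{Esum}
E(x)=\sum_{\mathbf N:\,Y<N\leq X^{1+7c}}\int\varpi(s)F_{\mathbf N}(x+Hs)\,ds+O(X^{-c/2}).
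\end{equation}
Also $|E(x)|\leq X^{1/8}$ by \eqref{kolesnik}, since $\frac{43}{96}-\frac13<\frac18$.

Let $X^{-c/4}\leq V\leq X^{1/8}$, and suppose that $|E(x)|>V$. There are $O(\log^3X)$ pieces in \eqref{Esum}. So for one of them, $|S(3(Nx')^{1/3})|\geq\lambda^2V(\log X)^{-4}$ at some $x'\in[x,x+H]$. With $T=3(NX)^{1/3}$ we have
\[
\lambda\geq X^{1/3000},\qquad\lambda^{2-7c}\leq T\leq\lambda^{1002},\qquad(T/\lambda)^{3/8}\geq X^{1/8}.
\]
By Proposition~\ref{prop:main}, the points of $[T,2T]$ at which $|S|$ is this large are covered by $O(TV^{-4}\lambda^{-\delta_0}\log^{16}X)$ intervals of length $2$. Each such interval accounts for a set of $x$ of measure $\ll X/T+H\ll X^{1+2c}/T$. Since $\delta_0/3000>3c$, we obtain
\[
\operatorname{meas}\{x\in[X,2X]:|E(x)|>V\}\ll X^{1-c}V^{-4}.
\]
Summing over dyadic $V$ gives
\begin{equation}\label{Ebound}
\frac1X\int_X^{2X}|E(x)|^{4+c}\,dx\ll X^{-c/2}.
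\end{equation}

We turn to $F_0$. Let $\theta_q$, for cube-free $q$, be independent random variables that are uniformly distributed on $[0,1]$. Put
\[
\cX=\sum_{q\text{ cube-free}}\ \sum_{m\geq1}\frac{d_3(qm^3)}{(qm^3)^{2/3}}\cos(2\pi m\theta_q),
\]
and define $\cX_0$ in the same way with $b$ in place of $d_3$. The inner sums are independent, have mean zero, and are $O(q^{-11/20})$. For $\cX-\cX_0$ they are $O(Y^{-1/10}q^{-11/20})$. By the Marcinkiewicz--Zygmund inequality, the series $\cX$ converges in $L^6$, and
\begin{equation}\label{model}
\big(\E|\cX-\cX_0|^6\big)^{1/6}\ll Y^{-1/10}.
\end{equation}

Let $j\leq6$. Expanding $F_0^j$ gives exponentials $e(3\vartheta x^{1/3})$, where $\vartheta=\pm n_1^{1/3}\pm\cdots\pm n_j^{1/3}$. The absolute values of the coefficients sum to $O(Y^3)$. The cube roots of the cube-free integers are linearly independent over $\mathbb Q$ \cite{besicovitch}, so the terms with $\vartheta=0$ sum to $\E\cX_0^j$. A nonzero $\vartheta$ is an algebraic integer of degree at most $3^6$ whose conjugates are $O(Y^{1/3})$, so $|\vartheta|\gg Y^{-243}$. Since $Y^{246}X^{-1/3}\leq X^{-1/12}$, integration by parts gives
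\begin{equation}\label{F0}
\int_X^{2X}x^{j/3}F_0^j(x)\,dx=\E\cX_0^j\int_X^{2X}x^{j/3}\,dx+O\big(X^{1+j/3-1/12}\big).
\end{equation}
In particular, $\int_X^{2X}F_0^6\,dx\ll X$. From \eqref{Ebound}, \eqref{model}, \eqref{F0} and H\"older's inequality, we conclude that
\[
\int_X^{2X}\Delta_3^j(x)\,dx=\frac{\E\cX^j}{(\pi\sqrt3)^j}\int_X^{2X}x^{j/3}\,dx+O(X^{1+j/3-\delta})\qquad(j=3,4)
\]
for some small $\delta>0$.

The expansion of $\E\cX_0^j$ has nonnegative terms. Letting $Y\to\infty$ and using \eqref{model}, we see that the three series in Theorem~\ref{thm:main} converge, and that
\[
\E\cX^3=\tfrac34s_{2,1},\qquad\E\cX^4=\tfrac38s_{2,2}+\tfrac12s_{3,1}.
\]
Theorem~\ref{thm:main} follows on summing over dyadic intervals.

Finally, \eqref{Ebound} and \eqref{F0} show that $X^{-1}\int_1^X|x^{-1/3}\Delta_3(x)|^{4+c}\,dx$ is bounded. By \cite{hb92}, the function $x^{-1/3}\Delta_3(x)$ has a limiting distribution with a density. For $0<A<4+c$, uniform integrability now shows that $X^{-1}\int_1^X|x^{-1/3}\Delta_3(x)|^A\,dx$ tends to the $A$th absolute moment of that distribution, which is finite and positive. Integration by parts gives Theorem~\ref{thm:real} with $A_0=4+c$.

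\section{The mean square of \texorpdfstring{$\Delta_4(x)$}{Delta4(x)}}\label{sec:four}

Tong's theorem (\cite{tong}; see also \cite{ctz}) states for $k=4$ that if $\frac12\leq\sigma<\frac58$ and $\int_1^T|\zeta(\sigma+it)|^8\,dt\ll T^{1+\eps}$, then the formula in Theorem~\ref{thm:four} holds with the error term $O(X^{2-\frac{3-4\sigma}{7-8\sigma}+\eps})$. Since $\frac{3-4\sigma}{7-8\sigma}>\frac14$, it suffices to prove the first assertion of Theorem~\ref{thm:four}.

De Faveri and Pandey \cite[Theorem~1.2]{dfp} proved that, for some fixed $\beta\in(0,1)$,
\begin{equation}\label{twelfth}
\int_0^T|\zeta(\tfrac12+it)|^{12}\,dt\ll T^{2-\beta}.
\end{equation}
Let $Z_N(t)=\sum_{N<n\leq2N}n^{-it}$. For $T\leq t\leq2T$ and $\frac12\leq\sigma<1$, the approximate functional equation \cite[Chapter~4]{titchmarsh}, partial summation and Perron's formula give
\[
\zeta(\sigma+it)\prec1+\sum_{N=2^j\leq T^{1/2}}N^{-\sigma}\int_{-T/2}^{T/2}\frac{|Z_N(t+u)|}{1+|u|}\,du.
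\]
It is therefore enough to find a $\delta_1\in(0,1)$ such that
\begin{equation}\label{eighth}
\int_T^{2T}|Z_N(t)|^8\,dt\prec TN^{5-\delta_1}\qquad(1\leq N\leq2T^{1/2}),
\end{equation}
for then we may take $\sigma=(5-\delta_1)/8$. We may assume that $N$ is large. Perron's formula also gives
\[
Z_N(t)\prec1+N^{1/2}\int_{-T/2}^{T/2}\frac{|\zeta(\frac12+it+iu)|}{1+|u|}\,du.
\]
By the fourth moment of $\zeta$ and \eqref{twelfth}, it follows that
\begin{equation}\label{Zmoments}
\int_T^{2T}|Z_N|^4\,dt\prec TN^2,\qquad\int_T^{2T}|Z_N|^{12}\,dt\prec T^{2-\beta}N^6.
\end{equation}

If $N\geq T^{1/2-\beta/4}$, then \eqref{Zmoments} and the Cauchy--Schwarz inequality show that the integral in \eqref{eighth} is $\prec T^{3/2-\beta/2}N^4\leq T^{1-\beta/4}N^5$, which suffices.

Otherwise $T\geq(N^2)^{1+\beta/2}$. Then Theorem~\ref{thm:large} applies to $Z_N^2$, which has length $N^2$, with $f(u)=-(\log u)/2\pi$ and $\eta=\beta/2$. Let $\delta=\eta/3000$. We split the integral according to the size of $Z_N$, and we bound each part by sums over $1$-separated sets where needed.

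The set where $|Z_N|\leq N^{3/4-\delta/2}$ contributes $\prec TN^{5-2\delta}$, by \eqref{Zmoments}. On the set where $N^{3/4-\delta/2}<|Z_N|\leq N^{3/4+\delta/4}$, Theorem~\ref{thm:large} gives $\int|Z_N|^4\prec TN^{2-2\delta}$, so this set contributes $\prec TN^{5-\delta}$. Lastly, let $V\geq N^{3/4+\delta/4}$. By Lemma~\ref{lem:classical} applied to $Z_N^2$, and by \eqref{Zmoments}, the set where $V<|Z_N|\leq2V$ contributes
\[
\prec\min\big\{V^4N^4+TN^8V^{-4},\ T^{2-\beta}N^6V^{-4}\big\}\ll TN^{5-\delta}+T^{1-\beta/2}N^5.
\]
Summing over dyadic $V$ proves \eqref{eighth}, and with it Theorem~\ref{thm:four}.

\end{document}
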